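\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathcal{C}}
\newcommand{\lrw}{\operatorname{lrw}}
\newcommand{\Ball}{\operatorname{Ball}}

\title{The Structure of Well Quasi Ordered Classes of Graphs\\ without Labels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a structure theorem for all hereditary classes of finite graphs that
are well-quasi-ordered by the induced subgraph relation. No assumption is made
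on labels, on clique-width, or on the number of forbidden subgraphs. Every
infinite such class reduces to its proper subclasses in one of two ways: by
deleting any one part of a partition of the vertices, or by cutting along a
tree of cuts of bounded rank. This gives an induction principle. We deduce that
every hereditary well-quasi-ordered class has linear neighbourhood complexity,
has an implicit representation, is polynomially $\chi$-bounded, has linear
clique-width $o(n)$, and contains $n^{o(n)}$ unlabelled graphs on $n$ vertices.
The last two bounds are best possible.
\end{abstract}

\section{Introduction}

To prove that finite graphs are well-quasi-ordered by minors \cite{RS04},
Robertson and Seymour first described how the graphs of a proper minor-closed
class are built. Higman's lemma \cite{Hig52} and Kruskal's theorem, which
underlie many termination arguments in verification \cite{FS01}, go in the same
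direction, from a way of building objects to a well-quasi-order. This paper
goes in the opposite direction, for the induced subgraph relation. We ask what
a hereditary class of graphs looks like if all we know is that it is
well-quasi-ordered (wqo).

This is now well understood under the stronger hypothesis, introduced by Pouzet
\cite{Pou72}, that the class remains wqo when its vertices carry labels.
Daligault, Rao and Thomass\'e \cite{DRT10} treated classes generated by relabel
functions. Lopez \cite{Lop24} treated classes of bounded linear clique-width,
and Dumas and Lopez \cite{DL26} those of bounded clique-width. Finally, Duron,
M\"ahlmann and Toru\'nczyk \cite{DMT26} proved that a hereditary class that is
wqo with two labels has bounded clique-width, which settled Pouzet's conjecture
for graphs. In particular such a class has exponentially many graphs. Both
conclusions had been asked for without labels.

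\begin{question}[\cite{DRT10}]\label{q:width}
Does every hereditary wqo class of graphs have bounded clique-width?
\end{question}

\begin{question}[{\cite[Problem 5]{PZ21}, \cite[Problem 1.13]{PT08}}]\label{q:growth}
Is the number of unlabelled $n$-element members of a hereditary wqo class
bounded by an exponential in $n$?
\end{question}

Lozin, Razgon and Zamaraev \cite{LRZ18} answered Question~\ref{q:width}
negatively with their \emph{power graphs}, whose clique-width is logarithmic.
Structural results without labels have since required a further hypothesis,
such as excluding a biclique \cite{ALR19} or having two forbidden induced
subgraphs \cite{DLP18}. In general, a wqo class has no long induced cycles and
is therefore $\chi$-bounded \cite{CSS17}. We are not aware of an earlier
decomposition theorem for these classes, of a sublinear bound on their
clique-width, or even of a factorial bound on their growth.

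\subparagraph*{Contributions.}
Our main result (Theorem~\ref{thm:main}) is that every infinite hereditary wqo
class $\C$ is of one of two kinds. Either, for every $m$, its graphs can be
partitioned into $m$ parts so that deleting any one part leaves a graph of a
fixed proper subclass of $\C$. Or its graphs are glued from graphs of a proper
subclass, along a tree of cuts of bounded rank. The hereditary subclasses of
$\C$ are well-founded, so every hereditary wqo class is reached from the finite
classes by iterating these two operations.

We use this to prove (Theorem~\ref{thm:consequences}) that every hereditary wqo
class has linear neighbourhood complexity, has adjacency labels of $O(\log n)$
bits, and is polynomially $\chi$-bounded. We also prove that its $n$-vertex
graphs have linear clique-width $o(n)$, and that there are $n^{o(n)}$ of them
up to isomorphism. A variation on the power graphs shows that neither bound can
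be improved (Proposition~\ref{prop:optimal}). These two bounds are therefore
the exact answers, for graphs, to Questions~\ref{q:width} and~\ref{q:growth}.

The closest earlier work is \cite{DMT26}, and we borrow its plan of first
proving monadic dependence and then separating well-linked sets. That proof
uses labels in both steps. We replace them in two ways. Lemma~\ref{lem:local}
shows that two well-linked sets behave almost like labelled vertices, because
some embedding must fix most of their surroundings. Lemma~\ref{lem:insulation}
finds the required separations by repeatedly embedding a class into itself.

\subparagraph*{Outline.}
Section~\ref{sec:prelim} fixes notation, quotes the results we need, and
defines the two operations. Section~\ref{sec:structure} proves the structure
theorem and Section~\ref{sec:consequences} draws its consequences. The proofs
of the intermediate statements are given in full in
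Appendices~\ref{app:structure} and~\ref{app:consequences}.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite, simple and undirected, and classes are counted up to
isomorphism. A \emph{copy} of $\Gamma$ in $G$ is a set of vertices inducing a
graph isomorphic to $\Gamma$, and $G$ is \emph{$\Gamma$-free} if there is none.
A class is \emph{hereditary} if it is closed under induced subgraphs. It is
\emph{wqo} if in every infinite sequence of its members some graph has a copy
in a later one. Every infinite sequence then has an infinite increasing
subsequence, and there is no infinite strictly decreasing chain of hereditary
subclasses. If $\Gamma\in\C$, the $\Gamma$-free graphs of $\C$ form a proper
subclass. We write $\Ball^r_G(R)$ for the set of vertices at distance at most
$r$ from $R$.

\subsection{Cuts and Flips}

For $X\subseteq V(G)$, the \emph{cut-rank} $\rho_G(X)$ is the rank over
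$\mathbb{F}_2$ of the adjacency matrix between $X$ and $V(G)\setminus X$. It is
symmetric and submodular \cite{OS06}, so that
\begin{equation}\label{eq:submod}
\rho(X\cup Y)+\rho(X\cap Y)\le\rho(X)+\rho(Y),\qquad
\rho(X\setminus Y)+\rho(Y\setminus X)\le\rho(X)+\rho(Y).
\end{equation}
The \emph{atoms} of $X$ are its classes of vertices with the same neighbours
outside $X$. Their number lies between $\rho(X)$ and $2^{\rho(X)}$. The
\emph{linear rank-width} $\lrw(G)$ is the least $k$ such that $V(G)$ has an
ordering whose prefixes all have cut-rank at most $k$. Rank-width is defined
likewise, with the subtrees of a binary tree in place of prefixes. It is
bounded on the same classes as clique-width \cite{OS06}.

A set $W$ is \emph{$\lambda$-linked} in $G$ if every $X\subseteq V(G)$
satisfies
\[
\min(|W\cap X|,|W\setminus X|)\le\lambda\,(\rho_G(X)+1).
\]
A set that is $\lambda$-linked in an induced subgraph of $G$ is
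$\lambda$-linked in $G$.

\begin{fact}[{\cite[Theorem 5.2]{OS06}}]\label{fact:linked}
A graph of rank-width greater than $w$ has a set $W$ of $w$ vertices that is
\emph{well-linked}: $\min(|W\cap X|,|W\setminus X|)\le\rho(X)$ for every $X$.
\end{fact}

A \emph{$k$-flip} of $G$ is obtained by partitioning $V(G)$ into at most $k$
parts and complementing the edges between some pairs of possibly equal parts.
It changes every cut-rank by at most $k$. For $P\subseteq V(G)$, the
\emph{$P$-cells} are the singletons of $P$ and the classes of vertices outside
$P$ with the same neighbours in $P$.

We use \emph{monadic dependence} only through the next two facts. The
\emph{star $r$-crossing} of order $\ell$ has \emph{roots} $a_i,b_j$ and
disjoint $r$-vertex paths $\pi_{i,j}$, for $1\le i,j\le\ell$. The root $a_i$ is
adjacent to the start of each $\pi_{i,j}$, and $b_j$ to the end of each
$\pi_{i,j}$. The \emph{clique $r$-crossing} also makes the neighbourhood of
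each root a clique. In the \emph{half-graph $r$-crossing}, $a_i$ is instead
adjacent to the start of $\pi_{i',j}$ whenever $i\le i'$, and $b_j$ to the end
of $\pi_{i,j'}$ whenever $j\le j'$. The \emph{comparability grid} of order
$\ell$ is the comparability graph of the product order on $\{1,\dots,\ell\}^2$.

\begin{fact}[{\cite[Theorem 1.6]{DMT24}}]\label{fact:patterns}
Let $\C$ be hereditary and not monadically dependent. Then $\C$ contains all
comparability grids, or there are $r,q\ge1$ and one of the three types of
$r$-crossing such that $\C$ contains a $q$-flip of every crossing of that type.
\end{fact}

\begin{fact}[Flip-separability \cite{BB25}]\label{fact:sep}
Let $\C$ be monadically dependent. For all $r$ and $\varepsilon>0$ there is $k$
such that every $G\in\C$ with nonnegative vertex weights has a $k$-flip in
which each vertex is isolated or has a ball of radius $r$ carrying at most an
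$\varepsilon$-fraction of the total weight.
\end{fact}

In \cite{BB25} the bound is stated for the vertices that themselves carry at
most an $\varepsilon$-fraction of the weight. There are fewer than
$1/\varepsilon$ other vertices. Isolating them is a further flip of bounded
size, which only shrinks balls.

\subsection{Building Classes of Graphs}

The first operation is in the spirit of Baker's technique, see \cite{Dvo16}.

\begin{definition}
A hereditary class $\C$ is \emph{fragile} if for every $m\ge2$ there is a
proper hereditary subclass $\C'$ such that every $G\in\C$ has a partition
$V_1,\dots,V_m$ of its vertices, possibly with empty parts, with $G-V_i\in\C'$
for all $i$.
\end{definition}

The second follows \cite{BP20}. A \emph{decomposition} of $G$ is a rooted tree
whose leaves are the vertices of $G$ and whose inner nodes have at least two
children. We identify a node with the set of leaves below it. The
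\emph{diversity} is the largest number of atoms of a node. A \emph{$b$-torso}
of an inner node is any subgraph of $G$ induced by at most $b$ vertices from
each of its children.

\begin{definition}
A hereditary class $\C$ is \emph{glued} if there is $d$ such that for every $b$
there is a proper hereditary subclass $\C'$ such that every $G\in\C$ has a
decomposition of diversity at most $d$ whose $b$-torsos all belong to $\C'$.
\end{definition}

\begin{example}\label{ex:basic}
The class of disjoint unions of paths is fragile: colour each path cyclically
with $m$ colours. An infinite hereditary class of bounded rank-width is glued:
use a binary decomposition, and let $\C'$ consist of its graphs with at most
$2b$ vertices.
\end{example}

\section{Indivisible Classes and Cuts of Bounded Rank}\label{sec:structure}

We start by turning the failure of fragility into a Ramsey property. Say that
$\C$ is \emph{$p$-indivisible} if for every $\Gamma\in\C$ and every $q$ there
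is $\Gamma'\in\C$ such that each colouring of $V(\Gamma')$ with $q$ colours has
a copy of $\Gamma$ using at most $p$ colours.

\begin{lemma}[Dropping Colours]\label{lem:drop}
A hereditary class that is not fragile is $p$-indivisible for some $p\ge1$.
\end{lemma}

It remains to show that $p$-indivisible wqo classes are glued.

\subsection{Locality of Cuts}

In a wqo class, two large linked sets cannot be joined by many long paths and
nothing else, since varying the length of the paths would give an antichain.
The next lemma expresses this with cut-ranks. It is essential that $k$ does not
depend on the size $s$ of the two ends.

\begin{lemma}[Locality of Cuts]\label{lem:local}
For all $p,\lambda\ge1$ there are $k,w_0\ge1$ such that, for every hereditary
wqo class $\C$ and every $s$, some $N\ge1$ has the following property.

Let $G\in\C$ and let $B,B'$ be disjoint sets of at most $s$ vertices. Let
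$W\subseteq B$ and $W'\subseteq B'$ have at least $w_0$ vertices each and be
$\lambda$-linked in $G[B]$ and $G[B']$ respectively. Assume that for every set
$Y\supseteq B\cup B'$ of at most $N$ vertices there is $X$ with
$B\subseteq X\subseteq Y\setminus B'$ and $\rho_{G[Y]}(X)\le p$. Then some
$X\subseteq V(G)$ satisfies
\begin{equation}\label{eq:cut}
\rho_G(X)+|W\setminus X|+|W'\cap X|\le k.
\end{equation}
\end{lemma}

The proof takes minimal subgraphs in which \eqref{eq:cut} has no solution.
Outside $B\cup B'$ they have bounded linear rank-width. This forces some
embedding between two of them to fix most of $B\cup B'$, and we pull a cut back
along that embedding. Applying the lemma to a diagonal band in a crossing gives
the following statement, which \cite{DMT26} proves with two labels.

\begin{lemma}[Monadic Dependence]\label{lem:dependent}
Every hereditary wqo class is monadically dependent.
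\end{lemma}

\subsection{Separating Linked Sets in Indivisible Classes}

In a $p$-indivisible class, a large enough graph contains a copy of $\Gamma$
that meets only $p$ of the $P$-cells. Under monadic dependence, the same holds
for a whole ball around the copy, in a suitable flip.

\begin{lemma}[Insulation]\label{lem:insulation}
Let $\C$ be hereditary, monadically dependent and $p$-indivisible. For all
$r,s\ge1$ there is $k$ such that for every $\Gamma\in\C$ some $\Gamma'\in\C$
has the following property. For every $G\in\C$, every copy $R$ of $\Gamma'$ in
$G$ and every $P\subseteq V(G)$ with $|P|\le s$, there are a copy
$R'\subseteq R$ of $\Gamma$ and a $k$-flip $G'$ of $G$ such that
$\Ball^r_{G'}(R')$ meets at most $p$ of the $P$-cells.
\end{lemma}

The size of the flip grows with the radius, but $p$ does not. Iterating the
lemma gives arbitrarily many nested layers, the removal of any one of which
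leaves a cut of rank at most $p$. This plays the role of the Separator Lemma of
\cite{DMT26}, and supplies the hypothesis of Lemma~\ref{lem:local}.

\begin{lemma}[Separation]\label{lem:separation}
Let $\C$ be hereditary, wqo, $p$-indivisible and of unbounded rank-width. There
are $k,\lambda\ge1$ such that for every $w$ some $\Gamma^*\in\C$ has the
following property. Every copy of $\Gamma^*$ in a graph $G\in\C$ contains sets
$W,W'$ of at least $w$ vertices that are $\lambda$-linked in $G$ and for which
\eqref{eq:cut} has a solution $X\subseteq V(G)$.
\end{lemma}

These cuts are then arranged into a tree by uncrossing, as is usual for
decompositions along tangles (compare \cite{GM15}).

\begin{lemma}[Decomposition]\label{lem:decomposition}
A hereditary class satisfying the conclusion of Lemma~\ref{lem:separation} is
glued.
\end{lemma}

\begin{theorem}[Main Result]\label{thm:main}
Every infinite hereditary class of graphs that is well-quasi-ordered by the
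induced subgraph relation is fragile or glued.
\end{theorem}
\begin{proof}
Let $\C$ be such a class and assume that it is not fragile. By
Lemma~\ref{lem:drop} it is $p$-indivisible for some $p$. If it has bounded
rank-width, it is glued by Example~\ref{ex:basic}. Otherwise
Lemma~\ref{lem:separation} applies, and $\C$ is glued by
Lemma~\ref{lem:decomposition}.
\end{proof}

\begin{corollary}[Induction Principle]\label{cor:induction}
Consider a property of hereditary classes that holds for finite classes. Assume
that it holds for a fragile or glued wqo class whenever it holds for all its
proper hereditary subclasses. Then it holds for every hereditary wqo class.
\end{corollary}
\begin{proof}
A hereditary wqo class without the property would contain a minimal hereditary
subclass without it. That subclass would be infinite, hence fragile or glued.
\end{proof}

\section{Width, Growth and Colouring}\label{sec:consequences}

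A class has \emph{linear neighbourhood complexity} if, for some $K$, the
vertices of any member $G$ have at most $K(|S|+1)$ distinct neighbourhoods in
any set $S\subseteq V(G)$. It has an \emph{implicit representation} if the
vertices of its $n$-vertex members can be given distinct words of $O(\log n)$
bits so that adjacency is a fixed function of the two words. It is
\emph{polynomially $\chi$-bounded} if the chromatic number of its members is
bounded by a polynomial in their clique number.

\begin{theorem}[Consequences of Well-Quasi-Ordering]\label{thm:consequences}
Let $\C$ be a hereditary class of graphs that is well-quasi-ordered by the
induced subgraph relation. Then:
\begin{enumerate}
\item $\C$ has linear neighbourhood complexity;
\item $\C$ has an implicit representation;
\item $\C$ is polynomially $\chi$-bounded;
\item the $n$-vertex graphs of $\C$ have linear clique-width $o(n)$;
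\item $\C$ contains $n^{o(n)}$ graphs on $n$ vertices, up to isomorphism.
\end{enumerate}
\end{theorem}

Each item is an application of Corollary~\ref{cor:induction}. For instance, in
a fragile class one reaches a proper subclass by deleting at most $n/m$
vertices, which changes the linear rank-width by at most $n/m$. For item~5 the
same idea is combined with Shearer's inequality.

The last two items are optimal. To see this we modify the power graphs of
\cite{LRZ18} so that each scale carries many cliques instead of one.

\begin{proposition}[Optimality]\label{prop:optimal}
For every function $f(n)=o(n)$ there is a hereditary wqo class that contains,
for all large $n$, an $n$-vertex graph of clique-width at least $f(n)$ and at
least $n^{f(n)}$ pairwise non-isomorphic $n$-vertex graphs.
\end{proposition}

\section{Outlook}

\subparagraph*{Removing the Gluing.}
We conjecture that every $p$-indivisible hereditary wqo class has bounded
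clique-width. Lemma~\ref{lem:separation} does not prove this. If it is true,
gluing is needed only for classes of bounded clique-width, and the graphs of
any hereditary wqo class can be brought to bounded clique-width by deleting an
arbitrarily small fraction of their vertices.

\subparagraph*{Effectivity.}
The results of \cite{Lop24,DL26} come with algorithms. Our constants are
obtained by contradiction from the well-quasi-ordering, and we give no
algorithm for the decompositions. It would be interesting to compute them, at
least for a fixed class.

\subparagraph*{Other Structures.}
Question~\ref{q:growth} was asked for all relational structures of bounded
arity. Our proof relies on cut-rank and on flips, and we do not know whether
the bound $n^{o(n)}$ holds beyond graphs.

\appendix

\section{Proofs of Section~\ref{sec:structure}}\label{app:structure}

\begin{proof}[Proof of Lemma~\ref{lem:drop}]
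As $\C$ is not fragile, there is $m\ge2$ with the following property. For every
$\Gamma\in\C$ there is $\Gamma^+\in\C$ such that, in each partition of
$\Gamma^+$ into $m$ parts, some part is avoided by a copy of $\Gamma$.

We show that $\C$ is $(m-1)$-indivisible, by induction on the number $q$ of
colours. For $q<m$ take $\Gamma'=\Gamma$. For $q\ge m$, let $\Gamma_1$ be the
graph given for $\Gamma$ and $q-1$ colours, and take $\Gamma'=\Gamma_1^+$.
Given a colouring of $\Gamma'$, split the colours into $m$ nonempty groups.
Some copy of $\Gamma_1$ avoids a group, so it uses at most $q-1$ colours. It
therefore contains a copy of $\Gamma$ using at most $m-1$ colours.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Put $k=p+2\lambda(p+1)$, $a=\lambda(k+p+2)$ and $w_0=2a+2$. Suppose that for
some $\C$ and $s$ there is a counterexample $G_N$ for every $N$. Keeping
infinitely many $N$, we may assume that the sets $B,B',W,W'$ and the graph
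induced on $B\cup B'$ do not depend on $N$. For an induced subgraph $H$ of
$G_N$ containing $B\cup B'$, put
\[
f_H(X)=\rho_H(X)+|W\setminus X|+|W'\cap X|.
\]
This function is submodular. Let $H_N$ be a minimal such subgraph with
$\min f_{H_N}>k$.

\emph{Step 1: the graph $H_N-(B\cup B')$ has linear rank-width at most $k+1$.}
This is a standard argument for minimal linking structures, compare
\cite{LO23}. Write $H=H_N$ and let $v$ be a vertex outside $B\cup B'$. By
minimality, some $X$ has $f_{H-v}(X)\le k$. Then $f_H(X)$ and
$f_H(X\cup\{v\})$ are at most $k+1$. So the minimum of $f_H$ is $k+1$, and both
sets attain it.

By submodularity, the sets attaining the minimum are closed under union and
intersection. Let $X_0\subset\dots\subset X_\ell$ be a maximal chain of them.
Then $X_0\subseteq X$ and $X\cup\{v\}\subseteq X_\ell$, so
$v\in X_{i+1}\setminus X_i$ for some $i$. The sets $(X\cup X_i)\cap X_{i+1}$
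and $(X\cup\{v\}\cup X_i)\cap X_{i+1}$ attain the minimum, lie between $X_i$
and $X_{i+1}$, and differ exactly in $v$. Hence $X_{i+1}=X_i\cup\{v\}$. The
chain thus orders the vertices outside $B\cup B'$, and every prefix is the
restriction of a set of cut-rank at most $k+1$.

\emph{Step 2: an embedding that fixes most of $B\cup B'$.}
Call a set of vertices \emph{wide} if it induces a graph of linear rank-width
greater than $k+1$. Let $\nu(H)$ be the largest number of disjoint wide sets in
$H$. By Step~1, every wide set of $H_N$ meets $B\cup B'$, so $\nu(H_N)\le2s$.
As $\C$ is wqo, there is a subsequence $H^j=H_{N_j}$ on which $\nu$ is
constant, with embeddings $H^1\to H^2\to\cdots$, and with
$N_j\ge|V(H^i)|+2s$ for $i<j$.

Let $e_j\colon H^1\to H^j$ be the composite embedding. Its restriction to
$e_j^{-1}(B\cup B')$ is one of finitely many partial maps. Choose $i<j$ giving
the same partial map, and let $T\subseteq B\cup B'$ be its image. The composite
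embedding $h\colon H^i\to H^j$ satisfies $h\circ e_i=e_j$, so it fixes $T$
pointwise. The set $(B\cup B')\setminus T$ is disjoint from the image of $e_j$.
It is therefore not wide, since otherwise $\nu(H^j)>\nu(H^1)$.

\emph{Step 3: pulling back a cut.}
Apply the hypothesis on $G_{N_j}$ to $Y=h(V(H^i))\cup B\cup B'$, and let $X$ be
the preimage under $h$ of the resulting set. Then $\rho_{H^i}(X)\le p$, and $X$
contains $T\cap B$ and avoids $T\cap B'$.

The set $Z=B\setminus X$ avoids $T$, so it is not wide. It has cut-rank at most
$p$ in the graph on $B$. Hence $Z$ has an ordering whose prefixes have cut-rank
at most $k+1+p$ in that graph. As $W$ is $\lambda$-linked, each prefix contains
at most $a$ or at least $|W|-a\ge a+2$ vertices of $W$. This number starts at
$0$ and grows by at most one at a time, so $|W\cap Z|\le a<|W|/2$. Using
linkedness once more,
\[
|W\setminus X|=|W\cap Z|\le\lambda(p+1).
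\]
The same argument for $B'\cap X$ gives $|W'\cap X|\le\lambda(p+1)$. Hence
$f_{H^i}(X)\le k$, contrary to the choice of $H^i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dependent}]
Suppose that $\C$ is hereditary, wqo and not monadically dependent, and apply
Fact~\ref{fact:patterns}. Comparability grids contain all permutation graphs.
These include the paths with two leaves attached at each end, which form an
infinite antichain. So $\C$ contains a $q$-flip of every $r$-crossing of some
type.

Put $p=q+2$ and $\lambda=(r+1)q$. Take $k,w_0$ from Lemma~\ref{lem:local} and
fix $w\ge\max(w_0,2\lambda(k+1)+2)$. From a flipped crossing of large order
$\ell$, keep the roots and the paths $\pi_{i,j}$ with $|i-j|<w$. Call this
graph $G\in\C$. For $0\le t\le\ell-w$, let $B_t$ consist of the roots and paths
whose indices all lie in $(t,t+w]$, and let $W_t=\{a_{t+1},\dots,a_{t+w}\}$.

We claim that $W_t$ is $\lambda$-linked in $G[B_t]$. Let $X\subseteq B_t$ and
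$g=\min(|W_t\cap X|,|W_t\setminus X|)$. As $g\le w/2$, some $g$ roots $b_j$ of
$B_t$ lie on one side of the cut. Match them with $g$ roots $a_i$ on the other
side. In the unflipped crossing, each of the $g$ resulting paths
$a_i\pi_{i,j}b_j$ has an edge going from the side of $a_i$ to the side of
$b_j$. At least $g/(r+1)$ of these edges are at the same place along their
paths. They form the diagonal of a triangular submatrix of the cut matrix.
After the flip, $\rho_{G[B_t]}(X)\ge g/(r+1)-q$, which proves the claim.

Take $B=B_0$ and $B'=B_{\ell-w}$, whose sizes do not depend on $\ell$, and let
$N$ be given by Lemma~\ref{lem:local}. Give \emph{position} $i$ to $a_i$, $b_i$
and the vertices of $\pi_{i,j}$. If $\ell$ is large, any set
$Y\supseteq B\cup B'$ of at most $N$ vertices avoids an interval $(t,t+2w]$ of
positions lying between $B$ and $B'$. Let $X$ consist of the vertices of $Y$ of
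position at most $t$. In a star or clique crossing there is no edge between $X$
and $Y\setminus X$. In a half-graph crossing, the edges between them join every
$a_i\in X$ to every start and every $b_j\in X$ to every end. After the flip,
$\rho_{G[Y]}(X)\le q+2$.

Lemma~\ref{lem:local} now gives $X$ with $\rho_G(X)\le k$,
$|W_0\cap X|\ge w-k$ and $|W_{\ell-w}\cap X|\le k$. The number $|W_t\cap X|$
changes by at most one when $t$ increases by one. So it equals
$\lfloor w/2\rfloor>\lambda(k+1)$ for some $t$, contradicting the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:insulation}]
Let $k$ be given by Fact~\ref{fact:sep} for radius $r+1$ and
$\varepsilon=1/(2ps)$, and put $m=2k+2$. Suppose that for some $\Gamma$ no
$\Gamma'$ works. We build graphs $\Gamma_0,\dots,\Gamma_m\in\C$, each an
induced subgraph of the next.

Choose $\Gamma_0$ by indivisibility, for $\Gamma$ and $2^m$ colours. Given
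$\Gamma_{i-1}$, choose $\Gamma'$ by indivisibility, for $\Gamma_{i-1}$ and
$s+2^s$ colours. As $\Gamma'$ does not work, there is a counterexample made of
a graph $\Gamma_i$, a copy $R$ of $\Gamma'$ and a set $P_i$. Colour $R$ by the
$P_i$-cells, and identify $\Gamma_{i-1}$ with a copy inside $R$ that meets at
most $p$ cells. This gives:
\begin{quote}
$(*)$ For every copy $R'$ of $\Gamma$ in $\Gamma_{i-1}$ and every $k$-flip of
$\Gamma_i$, the ball of radius $r$ around $R'$ contains a vertex whose
$P_i$-cell does not meet $\Gamma_{i-1}$.
\end{quote}

Let $G=\Gamma_m$, and give each vertex $v$ the weight $|\{i:v\in P_i\}|$. The
total weight is at most $sm$. Let $G'$ be the $k$-flip given by
Fact~\ref{fact:sep}. Colour a vertex $x$ of $\Gamma_0$ with $\emptyset$ if it
is isolated in $G'$. Otherwise colour it with the set of indices $i$ such that
$P_i$ meets $\Ball^{r+1}_{G'}(x)$. Each colour has at most
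$\varepsilon sm=m/(2p)$ elements. Take a copy $R'$ of $\Gamma$ in $\Gamma_0$
using at most $p$ colours. The set $I$ of indices that belong to none of these
colours has at least $m/2>k$ elements.

For $i\in I$, apply $(*)$ to the restriction of $G'$ to $\Gamma_i$, and call
$z_i$ the resulting vertex. It is not in $R'$, so in $G'$ it is within distance
$r$ of a non-isolated vertex of $R'$. Hence, for every $j\in I$, the vertex
$z_i$ is not in $P_j$ and has no $G'$-neighbour in $P_j$.

Since $|I|>k$, there are $i<j$ in $I$ such that $z_i$ and $z_j$ lie in the same
part of the flip. They then have the same $G$-neighbours in $P_j$, so they lie
in the same $P_j$-cell. But $z_i$ is a vertex of $\Gamma_{j-1}$, which
contradicts the choice of $z_j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:separation}]
Put $\lambda=p+1$ and take $k,w_0$ from Lemma~\ref{lem:local}. We may assume
$w\ge w_0$. By Fact~\ref{fact:linked}, some $\Gamma\in\C$ has a well-linked set
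of $w+p$ vertices. Let $s=|V(\Gamma)|$ and take $N$ from
Lemma~\ref{lem:local}.

By Lemma~\ref{lem:dependent} we may use Lemma~\ref{lem:insulation}, which we
always do with radius $N$. Put $s_0=s$. For $0\le t\le N$, let $k_t$ be its
constant for $s_t$, and put $s_{t+1}=k_0\cdots k_t$. Put $\Gamma_N=\Gamma$, and
let $\Gamma_{t-1}$ be the graph it gives for $s_t$ and $\Gamma_t$. We show that
$\Gamma^*=\Gamma_{-1}$ works. Note that it contains a copy of $\Gamma$.

Let $R_{-1}$ be a copy of $\Gamma^*$ in $G\in\C$, and let $P_0\subseteq R_{-1}$
be a copy of $\Gamma$. For $t=0,\dots,N$, assume that $R_{t-1}$ and $P_t$ are
defined, with $|P_t|\le s_t$. Lemma~\ref{lem:insulation} gives a copy
$R_t\subseteq R_{t-1}$ of $\Gamma_t$ and a $k_t$-flip $G_t$ of $G$ such that
$\Ball^N_{G_t}(R_t)$ meets at most $p$ of the $P_t$-cells. Put
\[
Z_t=\bigcap_{a\le t}\Ball^{N-t}_{G_a}(R_t),\qquad\text{and, for }t<N,\qquad
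Z_t^-=\bigcap_{a\le t}\Ball^{N-t-1}_{G_a}(R_t).
\]
For every $u\notin Z_t$ there is $a\le t$ such that $u$ has no $G_a$-neighbour
in $Z_t^-$. Whether $u$ is adjacent in $G$ to a vertex $v\in Z_t^-$ then
depends only on the part of $v$ in the flip $G_a$. So the vertices of $Z_t^-$
have at most $s_{t+1}$ distinct $G$-neighbourhoods outside $Z_t$. Let $P_{t+1}$
be a set of at most $s_{t+1}$ vertices outside $Z_t$ on which these
neighbourhoods are pairwise different. This completes the construction.

We have $Z_{t+1}\subseteq Z_t^-\subseteq Z_t$, and $Z_{t+1}$ meets at most $p$
of the $P_{t+1}$-cells. Therefore:
\begin{quote}
$(**)$ The vertices of $Z_{t+1}$ have at most $p$ distinct neighbourhoods
outside $Z_t$.
\end{quote}

Put $B=P_0\setminus Z_0$ and $B'=R_N\subseteq Z_N$. The set $B'$ is a copy of
$\Gamma$, so it has a well-linked set $W'$ of $w+p$ vertices. The set $Z_0$
meets at most $p$ of the $P_0$-cells, so $B$ is a copy of $\Gamma$ minus at
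most $p$ vertices. Deleting them lowers cut-ranks by at most $p$. What remains
of the well-linked set is thus a $(p+1)$-linked set $W$ of $G[B]$, with
$|W|\ge w$.

A set $Y\supseteq B\cup B'$ of at most $N$ vertices avoids one of the $N$
layers $Z_t\setminus Z_{t+1}$. The set $X=Y\setminus Z_t$ contains $B$, avoids
$B'$, and has $\rho_{G[Y]}(X)\le p$ by $(**)$. Lemma~\ref{lem:local} now gives
\eqref{eq:cut}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decomposition}]
Let $k,\lambda$ be as in Lemma~\ref{lem:separation} and put $d=2^{3k}$. Given
$b\ge1$, take $w>2\lambda(k+1)+b3^k$ and the corresponding $\Gamma^*$. Let
$\C'$ be the class of $\Gamma^*$-free graphs of $\C$. Fix $G\in\C$.

\emph{Claim.} For every $S\subseteq V(G)$ with $|S|\ge2$, there is a partition
of $V(G)$ into parts of cut-rank at most $k$, each containing at most half of
$S$, such that every set with at most $b$ vertices in each part induces a graph
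of $\C'$.

The partition into singletons satisfies the first two conditions. Among the
partitions that do, choose one minimising $\sum_Y3^{\rho(Y)}$ over its parts
$Y$. For every set $X$ and every part $Y$ we then have
\[
\rho(X\cup Y)\le\rho(X)\quad\text{or}\quad\rho(X\setminus Y)\le\rho(X).
\]
Indeed, otherwise \eqref{eq:submod} shows that $Y\cap X$ and $Y\setminus X$
both have smaller cut-rank than $Y$, and splitting $Y$ lowers the sum.

Suppose that a copy of $\Gamma^*$ has at most $b$ vertices in each part, and
take $W,W',X$ as in Lemma~\ref{lem:separation}. Go through the parts one at a
time, adding each to $X$ or removing it from $X$ so that $\rho(X)$ does not
increase. At all times, one of $|W\cap X|$ and $|W\setminus X|$ is at most
$\lambda(k+1)$, and each step changes them by at most $b$. Since
$w>2\lambda(k+1)+b$, the inequality $|W\setminus X|\le\lambda(k+1)$ is
preserved. So is $|W'\cap X|\le\lambda(k+1)$.

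In the end $X$ is a union of parts and has cut-rank at most $k$. Both $X$ and
its complement contain more than $b3^k$ vertices of the copy, hence more than
$3^k$ parts. One of the two contains at most half of $S$, and merging its parts
lowers the sum. This contradiction proves the claim.

We now build a decomposition from the root $V(G)$, keeping $\rho(X)\le3k$ for
every node $X$. If $|X|\ge2$, its children are the nonempty sets $X\cap Y$,
where $Y$ ranges over the partition given by the claim for the following set
$S$.
\begin{itemize}
\item If $\rho(X)\le2k$, take $S=X$. Each child is a proper subset of $X$, of
cut-rank at most $3k$ by \eqref{eq:submod}.
\item If $\rho(X)>2k$, let $S$ consist of $\rho(X)$ vertices outside $X$ whose
columns span the cut matrix of $X$. The cut matrix of $X\cap Y$ is then spanned
by the columns outside $Y$ and those of $S\cap Y$. So
$\rho(X\cap Y)\le k+\rho(X)/2<\rho(X)$, and in particular $X\cap Y\ne X$.
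\end{itemize}
The diversity is at most $d$, and all $b$-torsos are in $\C'$ by the claim.
\end{proof}

\section{Proofs of Section~\ref{sec:consequences}}\label{app:consequences}

All five items of Theorem~\ref{thm:consequences} are trivial for finite
classes. By Corollary~\ref{cor:induction}, when proving an item we may assume
that $\C$ is fragile or glued, and that the item holds for the subclass $\C'$
from the corresponding definition. In the glued case we always take $b\ge d$,
so that choosing one \emph{representative} in each atom of each child of a node
gives a graph of $\C'$. A \emph{central} node of a decomposition of an
$n$-vertex graph, for $n\ge2$, is the lowest node with more than $n/2$
vertices. Its children and its complement have at most $n/2$ vertices each.

\begin{proof}[Proof of Theorem~\ref{thm:consequences}, item 1]
Let $K$ be the constant of $\C'$, let $G\in\C$, and let $S\subseteq V(G)$ be
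nonempty.

\emph{Fragile case.} Take $m=4$, so that any three parts induce a graph of
$\C'$. It suffices to count the neighbourhoods in $S$ of the vertices of one
part $V_l$. Let $T_i$ be the set of their neighbourhoods in $S\cap V_i$. Let
$F$ be the graph on the disjoint union of $T_1,\dots,T_4$ in which two sets are
adjacent if they come from a common vertex of $V_l$. It has at most $K(|S|+4)$
vertices.

Let $U_i\subseteq T_i$ and $U_j\subseteq T_j$ be nonempty, with $i\ne j$. The
members of $U_i$ are distinguished by fewer than $|U_i|$ vertices of
$S\cap V_i$, and likewise for $U_j$. Since $G[V_i\cup V_j\cup V_l]\in\C'$,
there are at most $K(|U_i|+|U_j|)$ edges between $U_i$ and $U_j$. So $F$ is
$6K$-degenerate and has $O(|S|)$ cliques of size four. Distinct neighbourhoods
in $S$ give distinct such cliques.

\emph{Glued case.} Call a node \emph{marked} if it meets $S$. Call it
\emph{principal} if it is a marked leaf or has at least two marked children.
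There are at most $2|S|$ principal nodes, with at most $2|S|$ marked children
in total. For $v\notin S$, let $X$ be the lowest marked node containing $v$.

If $X$ is principal with $t$ marked children, the neighbourhood of $v$ in $S$
is determined by its atom in $X$ and by its neighbourhood among the
representatives of the marked children. The latter is the neighbourhood of a
representative of an unmarked child. This leaves at most $dK(dt+1)$
possibilities.

Otherwise $X$ lies on a maximal path of marked non-principal nodes, from a node
$X'$ down to the parent of a principal node $Y$. The neighbourhood of $v$ in
$S$ is determined by its atom in $X'$ and its adjacency to the atoms of $Y$.
This leaves at most $d2^d$ possibilities for each $Y$. The total, including the
vertices of $S$, is $O(|S|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:consequences}, item 2]
\emph{Fragile case.} Take $m=3$. A vertex stores its part and its words in the
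two graphs $G-V_i$ containing it. Any two vertices lie in a common $G-V_i$.

\emph{Glued case.} Let $X$ be the central node, $X_0$ its complement, and
$X_1,X_2,\dots$ its children in order of decreasing size. Then
$|X_i|\le\min(n/2,n/i)$ for $i\ge1$. We give each $v\in X_i$ a header of
$O(\log(i+2))$ bits that contains $i$ and determines adjacency between
different parts. We follow it by the word of $v$ in $G[X_i]$, defined
recursively. The header has $O(\log(n/|X_i|))$ bits, so the lengths add up to
$O(\log n)$.

A vertex of $X$ stores its atom in $X$, and a vertex of $X_0$ stores its
adjacency to these atoms. It remains to handle the graph $Q\in\C'$ on the
representatives of the children. Let $Q_j$ be the set of representatives of the
first $2^{2^j}$ children. Extend it to $Q_j^+$ by adding one vertex of $Q$ for
each neighbourhood in $Q_j$. By item~1, $|Q_j^+|=O(|Q_j|)$, so the graph
induced on $Q_j^+$ has words of $O(2^j)$ bits.

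Let $u$ be the representative of $v\in X_i$, and let $j$ be least with
$u\in Q_j$. The header of $v$ contains the word of $u$ in $Q_j^+$. For each
$j'<j$, it also contains the word in $Q_{j'}^+$ of a vertex with the same
neighbourhood as $u$ in $Q_{j'}$. This takes $O(2^j)=O(\log(i+2))$ bits. The
adjacency of two representatives is read in $Q_j^+$ for the smaller of their
two values of $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:consequences}, item 3]
In the fragile case take $m=2$ and colour the two parts separately.

In the glued case we use the main theorem of \cite{BP20}. For an inner node
$X$, let $G\langle X\rangle$ be the graph on $X$ formed by the edges between
distinct children. That theorem states that, for every $d$ and every hereditary
polynomially $\chi$-bounded class $\mathcal D$, the graphs having a
decomposition of diversity at most $d$ with all $G\langle X\rangle$ in
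$\mathcal D$ form a polynomially $\chi$-bounded class.

Let $H$ be an induced subgraph of some $G\langle X\rangle$. Choose a vertex of
$H$ in each atom of a child that meets $H$. In $G$ these vertices induce a
graph $Q\in\C'$, with $\chi(H)\le\chi(Q)$ and $\omega(Q)\le d\,\omega(H)$. So
the class $\mathcal D$ of all such $H$ is polynomially $\chi$-bounded, and the
theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:consequences}, item 4]
Let $g(n)$ and $g'(n)$ be the largest linear rank-width of a graph with at most
$n$ vertices in $\C$ and $\C'$ respectively. We prove by
Corollary~\ref{cor:induction} that $c=\limsup g(n)/n$ is zero. Clearly
$c\le1$.

\emph{Fragile case.} Deleting a smallest part gives $g(n)\le n/m+g'(n)$. So
$c\le1/m$ for every $m$.

\emph{Glued case.} Take a central node. Call \emph{large} its complement and
those of its children that have more than $b$ vertices. There are at most
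$n/b+1$ large sets, each of cut-rank at most $d$. The other children together
induce a graph of $\C'$. Order that graph first and then the large sets one
after another, each in an optimal way. This gives
\[
g(n)\le2d(n/b+1)+\max\bigl(g'(n),g(n/2)\bigr).
\]
Hence $c\le2d/b+c/2$ for every $b\ge d$, and $c=0$.

Finally, the atoms of a set of cut-rank $\rho$ are distinguished by $\rho$
outside vertices, so by item~1 there are $O(\rho+1)$ of them. Thus every
$n$-vertex graph of $\C$ has an ordering whose prefixes have $o(n)$ atoms. Add
the vertices in this order, with one label per atom and one spare label. This
is a linear clique-width expression with $o(n)$ labels.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:consequences}, item 5]
Let $u(n)$ be the number of graphs of $\C$ with $n$ vertices, and $u'(n)$ the
number of graphs of $\C'$ with at most $n$ vertices, up to isomorphism. We know
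that $\log u'(n)=o(n\log n)$.

\emph{Fragile case.} Let $m\ge3$. There is a family $\mathcal F$ of at least
$u(n)/(n+1)^m$ pairwise non-isomorphic graphs of $\C$ whose partitions have the
same part sizes. Realise them on one vertex set with one partition
$V_1,\dots,V_m$. Choose a uniformly random member of $\mathcal F$, apply a
uniformly random permutation preserving every $V_i$, and call the result
$\mathbf G$.

Let $\Lambda\le n\log n$ be the expected logarithm of the size of the orbit of
$\mathbf G$ under these permutations. The entropy of $\mathbf G$ is
$\log|\mathcal F|+\Lambda$. The graph $\mathbf G-V_i$ lies in one of at most
$m^nu'(n)$ orbits, and its orbit is no larger than that of $\mathbf G$. So its
entropy is at most $\log(m^nu'(n))+\Lambda$.

Every pair of vertices survives in at least $m-2$ of the graphs
$\mathbf G-V_i$. By Shearer's inequality \cite{CGFS86}, the sum of their
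entropies is at least $m-2$ times the entropy of $\mathbf G$. Therefore
\[
(m-2)\log|\mathcal F|\le m\log(m^nu'(n))+2\Lambda .
\]
So $\limsup\log u(n)/(n\log n)\le2/(m-2)$ for every $m$.

\emph{Glued case.} Let $n>b$, and call a node \emph{large} if it has more than
$b$ vertices. For a large node $X$, let $Q_X\in\C'$ be induced by all vertices
of its small children and the representatives of its large children. Put
$t_X=|V(Q_X)|$, so that $\sum_Xt_X\le(d+1)n$. The graph $G$ is determined up to
isomorphism by the following data:
\begin{itemize}
\item the tree of large nodes and the numbers $t_X$;
\item the isomorphism type of each $Q_X$, with the colouring of its vertices by
their atoms in $X$;
\item for each atom of each large child of $X$, the position of its
representative in $Q_X$.
\end{itemize}
Indeed, these data let us follow each vertex up the tree through the
representatives of its atoms. The adjacency of two vertices is then read in the
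lowest large node containing both.

The first item has $2^{O(n)}$ values. The second has at most
$2^{O(n)}\prod_Xu'(t_X)=n^{o(n)}$ values. In the third, a large child of $X$
contributes a factor of at most $(t_X+1)^d$. Those that are the only large
child of their parent contribute $2^{O(n)}$ in total. There are at most $2n/b$
others, since the tree of large nodes has at most $n/b$ leaves. So
$\limsup\log u(n)/(n\log n)\le2d/b$ for every $b\ge d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:optimal}]
Fix positive integers $N_1,N_2,\dots$ and put $D_i=\prod_{1\le j<i}N_j^2$.
Write a positive integer as $x=3^i(3m+r)$ with $r\in\{1,2\}$, and call $i$ its
\emph{level}. If $i=0$, the \emph{letter} of $x$ is $r$. Otherwise write
\[
\lfloor m/D_i\rfloor\bmod N_i^2=\alpha_1N_i+\alpha_2,
\qquad 0\le\alpha_1,\alpha_2<N_i,
\]
and let the letter of $x$ be $(i,\alpha_r)$. Join two integers if they are
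consecutive or have the same letter. Let $\C$ be the class of finite induced
subgraphs of this graph.

\emph{The class is wqo.} We argue as in \cite{LRZ18}. Adding a multiple of
$3^{i+1}D_{i+1}$ preserves the letter of every integer of level at most $i$.
Hence each graph of $\C$ has a copy in every long enough interval. Suppose that
no graph of a sequence $G_1,G_2,\dots$ has a copy in a later one. For some
$\ell$, the graphs $G_2,G_3,\dots$ are then induced by sets whose maximal runs
of consecutive integers have length at most $3^\ell$.

Such a run has at most one letter of level at least $\ell$, which we call
\emph{high}. Its \emph{type} is its word of letters, with the high letter
replaced by a star. There are finitely many types. A graph is described by the
vector counting its runs of each type without a high letter, and by the
multiset of the corresponding vectors for its high letters. These descriptions
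are wqo by the lemmas of Dickson and Higman. Domination between descriptions
gives an embedding of the graphs, a contradiction.

\emph{Encoding cubic graphs.} Let $i\ge1$ and let $H$ be a cubic graph on
$\{0,\dots,h-1\}$ with $h\le N_i$. For each edge $\alpha_1<\alpha_2$, put
$m=D_i(\alpha_1N_i+\alpha_2)$ and take the interval
$[3^i(3m+1),3^i(3m+2)]$. Its ends have the letters $(i,\alpha_1)$ and
$(i,\alpha_2)$. The intervals are disjoint and not consecutive, and by
periodicity their interiors all spell the same word. Their union induces a
graph $G_H\in\C$ with $\frac{3h}{2}(3^i+1)$ vertices.

Integers with the same letter are congruent modulo $3$, and every letter of
$G_H$ occurs at least three times. So the edges in no triangle are exactly
those between consecutive integers, and $G_H$ determines $H$ up to isomorphism.

Removing the cliques on the interior letters is a $3^i$-flip, which multiplies
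clique-width by $O(3^i)$. It leaves a graph of maximum degree three with $H$ as
a minor. In bounded degree, tree-width is at most linear in clique-width
\cite{GW00}. So $G_H$ has clique-width $\Omega(\mathrm{tw}(H)/3^i)$.

\emph{Choice of parameters.} We may assume $f\ge1$. For large $n$, let $i(n)$
be the largest $i$ with $27^i\le n/f(n)$. It tends to infinity, so we can
choose $N_i$ larger than every $n$ with $i(n)=i$. Given $n$, put $i=i(n)$ and
let $h$ be the largest even integer with $\frac{3h}{2}(3^i+1)\le n$. Pad each
$G_H$ to $n$ vertices with isolated vertices, namely large powers of $3$.

We have $h=\Theta(n/3^i)$. Hence $h=\Omega(n^{2/3})$, and $h/(3^if(n))$ tends
to infinity. For large even $h$ there are $h^{h/2}2^{-O(h)}$ non-isomorphic
cubic graphs on $h$ vertices \cite{Bol82}. Some of them are expanders
\cite{Bol88} and so have tree-width $\Omega(h)$. Both bounds follow.
\end{proof}

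\end{document}
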